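\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Cardy's bound and compactness of the moduli space\\ of chiral conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\cal A}}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{{\rm Tr}\,}

\section{Introduction}

\subsection{Central charge and the number of states}

The picture of mirror symmetry proposed by Kontsevich and Soibelman in [KS]
rests on an analogy between unitary conformal field theories (CFTs) and
Riemannian manifolds of non-negative Ricci curvature. The central charge $c$
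corresponds to the dimension. The smallest positive conformal dimension (the gap)
corresponds to the inverse square of the diameter. In this dictionary Gromov's
precompactness theorem becomes a conjecture ([KS], Section 2.1): theories with
$c$ bounded above and the gap bounded below form a compact space. Calabi-Yau
manifolds and their torus fibrations appear at the boundary, where the gap closes.

There has been much progress on the geometric half of this picture, see for
instance [BL], [Li]. The conjecture about CFTs is difficult already at the first
step, which is to bound the number of states of given energy uniformly in the
theory. The usual tool is modular invariance. It gives Cardy's asymptotic
formula for a single theory ([Ca]), and it bounds the number of heavy states in
terms of the number of light ones ([HS], [HKS]). It does not control the light
states. For example, all the functions $(j-744)^3+N(j-744)$, $N\ge 0$, are
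modular invariant and look like partition functions with $c=72$.

In this paper we prove the required bound, and the compactness, for
{\it chiral} theories, where the gap is automatic. We describe them as
conformal nets. The main result says that for every conformal net and $0<\beta\le 1$
$$\log \Tr e^{-\beta L_0}\le \frac{\pi^2c}{6\beta}+A\,c\,\log\frac{3c}{\beta},$$
where $A$ is an absolute constant. The first term is Cardy's, and it is sharp.
We do not assume rationality, modular invariance, or even that the eigenspaces
of $L_0$ are finite-dimensional. It follows that the chiral theories with
$c\le c_0$ form a compact space. It also follows that rational ones with bounded
central charge and bounded global dimension have only finitely many characters.

The proof compares two norms of one vector, the kernel $\Psi\in H\otimes H$ of
the operator $e^{-\beta L_0}$. Its Hilbert norm is the square root of a partition
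function. The second norm is the largest overlap of $\Psi$ with a vector created
from the vacuum by a contraction localized in an interval. We show that the two
norms are comparable once the complement of the interval is shorter than the
inverse of the energy. On the other hand, the overlap is a correlator of
operators placed on two concentric arcs. We draw a Jordan curve through both
arcs, and use the Virasoro algebra to turn it into the unit circle. The cost is
exponential in $c$ times the Loewner energy of the curve. The thin channel
between the arcs produces exactly Cardy's constant.

The closest earlier result is the theorem of Morinelli, Tanimoto and Weiner
[MTW] that every conformal net has the split property. We use this theorem. We
also borrow from it the idea that the Virasoro algebra controls correlators of
two intervals as holomorphic functions of $z^{L_0}$. Insertion of local operators
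along arcs in complex position appears in the work of Henriques and Tener [HT]
on the passage from nets to vertex operator algebras. We claim no priority for
the qualitative fact that each eigenspace of $L_0$ is finite-dimensional.
The finiteness of $\Tr e^{-\beta L_0}$ and estimates of Cardy type have been
used as additional axioms (see [GF], [BDL], [KL]). To our knowledge they have
not been derived from the basic axioms before, and no bound depending only on
$c$ was known.

We do not prove the conjecture of [KS] for non-chiral theories. Section 6.3
shows where the argument stops.

\subsection{Content of the paper}

Section 2 recalls conformal nets and states the bound. In Section 3 we show
that a state of energy at most $n$ is close to the vacuum on any interval much
shorter than $1/n$. Section 4 expresses the kernel of $z^{L_0}$ through a Jordan
curve. In Section 5 we choose the curve and finish the proof. Section 6 contains
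the applications to the moduli space. In the Appendix (Section 7) we derive from
known results a lower bound for the vacuum expectation value of a diffeomorphism.

\section{Chiral Conformal Field Theories}

\subsection{Conformal nets}

An interval is a non-empty, non-dense, connected open subset $I$ of the unit
circle $S^1$. We write $I'$ for the interior of its complement. Scalar products
are linear in the second argument. The letter $C$ denotes absolute constants,
which may change from line to line.

\begin{dfn} A conformal net consists of a Hilbert space $H$, a unit vector
$\Om$, von Neumann algebras $\A(I)$ on $H$, and a strongly continuous projective
unitary representation $U$ of ${\rm Diff}_+(S^1)$, such that:

a) $\A(I)\subset\A(K)$ if $I\subset K$, and $\A(I)$ commutes with $\A(I')$.

b) $U(\gamma)\A(I)U(\gamma)^{\ast}=\A(\gamma I)$, and $U(\gamma)$ commutes with
$\A(I)$ if $\gamma$ is the identity on $I$.

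c) On the M\"obius group $U$ is a true representation. Rotations act by
$e^{i\theta L_0}$ with $L_0\ge 0$, and $\ker L_0=\C\,\Om$.

d) $\Om$ is cyclic for the algebra generated by all $\A(I)$.
\end{dfn}

The spectrum of $L_0$ consists of integers. We put $H_n=\ker(L_0-n)$ and
$H_{\le n}=\oplus_{m\le n}H_m$, and denote by $P_n$ the projection onto $H_n$.
The tensor product of two conformal nets is a conformal net. We will need the
following facts.

(N1) The vector $\Om$ is cyclic and separating for $\A(I)$, and
$\A(I)'=\A(I')$. An operator belonging to $\A(I)$ for all $I$ containing a given
point is a scalar ([BGL], [GF]).

(N2) Choose a M\"obius coordinate $x$ in which the disc is the upper half-plane
and $I=\R_+$. Let $D(\lambda)$ represent the dilation $x\mapsto\lambda x$. The
modular operator of $(\A(I),\Om)$ satisfies $\Delta^{is}=D(e^{-2\pi s})$. The
modular conjugation $J$ implements the reflection $x\mapsto -x$, both on the
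M\"obius group and on the local algebras ([BGL], [GF]).

(N3) The representation $U$ comes from a unitary representation $(L_m)$ of the
Virasoro algebra with a scalar central charge $c$. Either $H=\C\,\Om$ or
$c\ge 1/2$; we exclude the first case. One has
$\|L_m\psi\|\le Cc(1+|m|)^{3/2}\|(L_0+1)\psi\|$. For a smooth complex vector
field $v=\sum v_me^{im\theta}\partial_\theta$ the operator $T(v)=\sum v_mL_m$
acts on the smooth vectors of $L_0$, with formal adjoint $T(\bar v)$. For real
$v$ it is essentially self-adjo, the vectors of finite energy form a core,
and $e^{iT(v)}$ represents the time one flow of $v$. The operators $U(\gamma)$
preserve smooth vectors, and $U(\gamma)T(v)U(\gamma)^{\ast}-T(\gamma_{\ast}v)$
is a scalar. Along a smooth path $\gamma_\tau$ the phases can be chosen so that
$\frac{d}{d\tau}U(\gamma_\tau)\Om=iT(\dot\gamma_\tau\circ\gamma_\tau^{-1})U(\gamma_\tau)\Om$.
Conversely, every unitary positive energy representation of the Virasoro algebra
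integrates to such a $U$ ([GW], [To], [CKLW], [FQS]).

(N4) If $K_1$ and $K_2$ have disjoint closures, then $a\otimes b\mapsto ab$
extends to an isomorphism of von Neumann algebras
$\A(K_1)\overline{\otimes}\A(K_2)\simeq\A(K_1)\vee\A(K_2)$ ([MTW]).

\subsection{The bound}

\begin{thm} There is an absolute constant $A$ with the following property. For
every conformal net of central charge $c$ and every $0<\beta\le 1$, the operator
$e^{-\beta L_0}$ is of trace class, and
$$\log \Tr e^{-\beta L_0}\le \frac{\pi^2c}{6\beta}+A\,c\,\log\frac{3c}{\beta}.$$
\end{thm}

\begin{cor} For every conformal net and every $n\ge 1$ one has
$$\log\dim H_{\le n}\le 2\pi\sqrt{cn/6}+Cc\log(3cn).$$
\end{cor}

{\it Proof.} Use $\dim H_{\le n}\le e^{\beta n}\Tr e^{-\beta L_0}$ with
$\beta=\min(1,\pi\sqrt{c/6n})$. $\blacksquare$

\begin{rmk} In particular, the effective central charge never exceeds $c$.
Equality holds for free bosons and for the theories of even lattices, so the
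constant $\pi^2/6$ cannot be improved. M\"obius symmetry alone gives no bound:
the tensor product of infinitely many free bosons has $\dim H_1=\infty$.
\end{rmk}

\section{States of bounded energy on a short interval}

\subsection{Vectors attached to points}

In this section we use the coordinate $x$ of (N2), normalized so that the center
of the disc is $x=i$. Then $J$ commutes with $L_0$ and preserves $\ker L_1$. We
call a vector $a\in H_h$ {\it real} if $L_1a=0$ and $Ja=(-1)^ha$.

For a real $a$ there is a unique holomorphic $H$-valued function $a(q)$ on the
upper half-plane such that $a(i)=a$ and
$$U(g)\,a(q)=g'(q)^h\,a(gq)$$
for all M\"obius transformations $g$ of the half-plane. In the disc coordinate
$\zeta$ it is a scalar multiple of $e^{\zeta L_{-1}}a$. One has
$$\|a(q)\|=({\rm Im}\,q)^{-h}\|a\|,\qquad Ja(q)=(-1)^ha(-\bar q).$$
Hence $a(q)$ has a distributional boundary value, which we denote by $a(f)$,
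$f\in C_c^{\infty}(\R)$. The derivatives $a^{(k)}(i)$ span the same space as the
vectors $L_{-1}^ka$. Therefore every $\psi\in H_{\le n}$ is a finite sum
\begin{equation}\label{expand}
\psi=\sum\lambda_{a,k}\,a^{(k)}(i)
\end{equation}
with real vectors $a$ and complex coefficients $\lambda_{a,k}$.

The next lemma is a weak form of the locality of the pointlike fields of [FJ].

\begin{lmm} Let $a,b$ be real vectors, and let $f_1,f_2$ be real test functions
supported in disjoint subintervals of $(-1,1)$. Then for every
$y\in\A(\{|x|>1\})$ one has $\la a(f_1),y\,b(f_2)\ra=\la b(f_2),y\,a(f_1)\ra$.
\end{lmm}

{\it Proof.} Let $f$ be real and supported in $\R_+$. The function
$\lambda\mapsto D(\lambda)a(f)$ continues to $0\le\arg\lambda\le\pi$, and its
value at $\lambda=e^{i\pi}$ is $(-1)^h\int f(x)a(-x)dx=Ja(f)$. By (N2) this says
that $J\Delta^{1/2}a(f)=a(f)$. By Tomita-Takesaki theory, $a(f)$ is then a limit
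of vectors $p\,\Om$ with self-adjoint $p\in\A(\R_+)$. By M\"obius covariance the
same holds for any interval containing the support of $f$.

Approximate $a(f_1)$ by $p_1\Om$ and $b(f_2)$ by $p_2\Om$ in this way. The
operators $p_1,p_2,y$ commute, so
$\la p_1\Om,yp_2\Om\ra=\la p_2\Om,yp_1\Om\ra$. $\blacksquare$

\subsection{Comparison with the vacuum}

\begin{prp} There is an absolute constant $A_0$ such that the following holds in
every conformal net. Let $n\ge 1$, let $\psi\in H_{\le n}$ be a unit vector, and
let $K$ be an interval of length $\ell$. Then for all $y\in\A(K)$
$$|\la\psi,y\psi\ra-\la\Om,y\Om\ra|\le A_0\,n\,\ell\,\|y\|.$$
\end{prp}

{\it Proof.} We may assume that $\ell<1/2$ and that the center of $K$ is
$x=\infty$. Then $K=\{|x|>1/u_0\}$ with $u_0=\tan(\ell/4)<1/4$. Fix
$y\in\A(\{|x|>1\})$ with $\|y\|\le 1$, and put
$$G(u)=\la D(\bar u)\psi,\,y\,D(u)\psi\ra .$$
Here $D(u)\psi=\sum\lambda_{a,k}u^{h_a+k}a^{(k)}(iu)$ by (\ref{expand}), so $G$
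is holomorphic for ${\rm Re}\,u>0$. As $y$ varies, $D(u_0)^{\ast}yD(u_0)$ runs
through the unit ball of $\A(K)$, and its vacuum expectation value is that of
$y$. So it suffices to prove that $|G(u_0)-\la\Om,y\Om\ra|\le Cnu_0$.

{\it Step 1. Continuation to the punctured disc.} The function
$F_{ab}(p,q)=\la a(\bar p),y\,b(q)\ra$ is holomorphic for
${\rm Im}\,p<0<{\rm Im}\,q$, and $F_{ba}(q,p)$ is holomorphic in the opposite
wedge. By Lemma 1 their boundary values agree on $\{p,q\in(-1,1),\,p\ne q\}$.
By the edge-of-the-wedge theorem ([SW]) they are restrictions of one function,
which is holomorphic in both wedges and near this set. Now
$$G(u)=\sum\bar\lambda_{a,k}\lambda_{b,l}\,u^{h_a+k+h_b+l}\,
\partial_p^k\partial_q^lF_{ab}(-iu,iu).$$
Hence $G$ continues to a single-valued holomorphic function on $0<|u|<1$. Since
$Ja^{(k)}(i)=(-1)^{h_a+k}a^{(k)}(i)$, the continuation is given for
${\rm Re}\,u<0$ by
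$$G(u)=\la D(-\bar u)J\psi,\,y\,D(-u)J\psi\ra .$$
In particular, $|G(u)|\le 1$ for all real $u\ne 0$ in the disc.

{\it Step 2. A bound away from the real axis.} The self-adjoint generator of $D$
is $(\kappa L_1+\bar\kappa L_{-1})/2$ with $|\kappa|=1$. The Gauss decomposition
in $SL_2$ gives, for $|\theta|<\pi/2$ and a suitable sign,
$$\|D(e^{i\theta})\psi\|=\|(\cos\theta)^{-L_0}e^{\pm\kappa\tan\theta\,L_1}\psi\| .$$
(For small $\theta$ the squares of both sides are given by the same convergent
power series, and they are analytic in $\theta$.) The norm of $L_1$ on $H_m$ is
at most $m$. Hence the norm of $e^{\tau L_1}$ on $H_{\le n}$ is at most
$(1+|\tau|)^n$, and $\|D(e^{i\theta})\psi\|\le(2/\cos^2\theta)^n$. The same holds
for $J\psi$. Thus
$$|G(u)|\le 4^n|\cos(\arg u)|^{-4n}.$$
For $0<r<R<1$ multiply $G$ by $(1+u^2/R^2)^{4n}(1+r^2/u^2)^{4n}$. The product is
bounded by $2^{10n}$ on the circles $|u|=r$ and $|u|=R$, hence between them.
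Letting $r\to 0$ and $R\to 1$, we get $|G(u)|\le 2^{12n}$ for $0<|u|\le 1/2$.

Therefore $G$ is holomorphic at $u=0$. By (N1), every weak limit point of
$D(u)^{\ast}yD(u)$ as $u\to 0+$ is a scalar, necessarily $\la\Om,y\Om\ra$. So
$G(0)=\la\Om,y\Om\ra$.

{\it Step 3. The derivative.} In each half of the disc $|u|<1/2$, the
subharmonic function $\log|G|$ is at most $0$ on the diameter and at most $Cn$
on the semicircle. For $|u|\le 1/3$ the harmonic measure of the semicircle is at
most $C|{\rm Im}\,u|$. Hence $\log|G(u)|\le Cn|{\rm Im}\,u|$ there. Cauchy's
estimate on discs of radius $1/(12n)$ gives $|G'(u)|\le Cn$ for
$0\le u\le 1/4$. The Proposition follows. $\blacksquare$

\begin{cor} Suppose that the length of $I'$ is at most $1/(A_0n)$. Then for
every $\psi\in H_{\le n}$ there is $v\in\A(I)$ such that $\|v\|\le 1$ and
$\la\psi,v\Om\ra\ge\|\psi\|/2$.
\end{cor}

{\it Proof.} Let $\|\psi\|=1$. Let $\xi$ be the vector of the natural cone of
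$(\A(I'),\Om)$ which defines the same state on $\A(I')$ as $\psi$. By the
Powers-St{\o}rmer inequality ([Ha]), $\|\xi-\Om\|^2$ is at most the distance
between this state and the vacuum state. By Proposition 1 the distance is at
most $1$, so $\la\xi,\Om\ra\ge 1/2$. There is a partial isometry
$v\in\A(I')'=\A(I)$ with $v^{\ast}\psi=\xi$, and then
$\la\psi,v\Om\ra=\la\xi,\Om\ra$. $\blacksquare$

\section{Correlators along a Jordan curve}

\subsection{Frames}

We call a smooth embedding $\G:S^1\to\C{\bf P}^1$ a {\it frame}. Let $f_+$ be a
conformal map of the unit disc onto the domain to the left of $\G$. Let $f_-$ be
a conformal map of the exterior of the disc onto the domain to the right. Put
$$\gamma_{\pm}=\G^{-1}\circ f_{\pm}\in{\rm Diff}_+(S^1),\qquad
\xi_{\pm}=U(\gamma_{\pm})\Om .$$
Up to phases, the unit vectors $\xi_{\pm}$ do not depend on the choice of
$f_{\pm}$. They do not change if $\G$ is composed with a complex M\"obius
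transformation.

We identify $\C^{\ast}$ with the cylinder $\R/2\pi\Z\times\R$ by
$\zeta=e^{i\theta-s}$. Suppose that $\G$ has $0$ on its left and $\infty$ on its
right. The angle between its tangent and the $\theta$-direction is then a
continuous real-valued function on the curve. A {\it winding function} of $\G$
is a Lipschitz extension $\varphi$ of this function to the cylinder, which is
constant near each end. The following lemma is proved in the Appendix.

\begin{lmm} For every frame $\la\xi_-,\xi_+\ra\ne 0$. If $\varphi$ is a winding
function of $\G$, then
$$|\la\xi_-,\xi_+\ra|^{-1}\le\exp\Bigl(\frac{c}{48\pi}\int|\nabla\varphi|^2\,d\theta\,ds\Bigr).$$
\end{lmm}

For a bounded operator $X$ on $H$ we define
$$\la X\ra_{\G}=\frac{\la\xi_-,X\xi_+\ra}{\la\xi_-,\xi_+\ra}.$$
If $\G$ is an orientation preserving diffeomorphism of the unit circle, then
$\la X\ra_{\G}=\la\Om,U(\G)XU(\G)^{\ast}\Om\ra$.

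\begin{lmm} a) The number $\la X\ra_{\G}$ is holomorphic in holomorphic families
of frames.

b) If $X\in\A(K_1)\vee\A(K_2)$, then $\la X\ra_{\G}$ does not change under
isotopies of $\G$ which are constant on $K_1\cup K_2$.
\end{lmm}

{\it Proof.} Let $\G_\tau$ be a smooth path, and let
$v=(\dot\G/\partial_\theta\G)\,\partial_\theta$. This is a complex vector field
on $S^1$. The maps $f_{\pm}$ can be chosen to depend smoothly on $\tau$.
Differentiating $f_{\pm}=\G\circ\gamma_{\pm}$, we get
$$\dot\gamma_{\pm}\circ\gamma_{\pm}^{-1}=(\gamma_{\pm})_{\ast}h_{\pm}-v,\qquad
h_{\pm}=(\dot f_{\pm}/f_{\pm}')\,\partial_\zeta .$$
The field $h_+$ is holomorphic in the disc, and $h_-$ is holomorphic in its
exterior. Hence $T(h_+)$ and $T(\bar h_-)$ involve only $L_m$ with $m\ge -1$,
and they annihilate $\Om$. The left-hand side is a real vector field, so for the
sign $-$ we may conjugate the equation. By (N3) we obtain
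$$\dot\xi_+\equiv -iT(v)\xi_+ \pmod{\C\,\xi_+},\qquad
\dot\xi_-\equiv -iT(\bar v)\xi_- \pmod{\C\,\xi_-}.$$
The scalar terms cancel in the ratio defining $\la X\ra_{\G}$. Since also
$\la T(\bar v)\xi_-,\xi_+\ra=\la\xi_-,T(v)\xi_+\ra$, we find
$$\frac{d}{d\tau}\la X\ra_{\G}=
i\,\frac{\la T(\bar v)\xi_-,X\xi_+\ra-\la\xi_-,XT(v)\xi_+\ra}{\la\xi_-,\xi_+\ra}.$$
This expression is complex-linear in $v$, which proves a). If $v$ vanishes on
$K_1\cup K_2$, the flows of its real and imaginary parts commute with $X$. Then
the numerator vanishes, which proves b). $\blacksquare$

\subsection{The kernel of $z^{L_0}$}

For $0<t<1$ put $I_t=\{e^{i\theta}\,|\,t<\theta<2\pi-t\}$. Let $\Theta$ be the
modular conjugation of the upper half-circle. It is an antiunitary involution,
commutes with $L_0$, and satisfies $\Theta\A(I_t)\Theta=\A(I_t)$. For $|z|<1$ we
define a linear functional on the algebraic tensor square of $\A(I_t)$ by
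$$\Phi_z(a\otimes b)=\la\Theta b\,\Om,\,z^{L_0}a\,\Om\ra .$$

\begin{prp} Let $0<|z|<1$. Suppose that a smooth oriented Jordan curve runs
counterclockwise along the arc $\overline{I_t}$, and clockwise along the arc
$z\overline{I_t}$. Then $\Phi_z$ extends to a normal functional on
$\A(I_t)\overline{\otimes}\A(I_t)$, of norm at most $|\la\xi_-,\xi_+\ra|^{-1}$.
Here $\xi_{\pm}$ are taken for any parametrization of the curve. The extension
is norm continuous in smooth families of such curves.
\end{prp}

{\it Proof.} The number $|\la\xi_-,\xi_+\ra|$ does not depend on the
parametrization, so we are free to choose one.

Let $\Delta$ and $J$ be the modular data of the larger interval $I_{t/2}$. In the
coordinate (N2) for this interval define $\delta_w(x)=e^{2\pi iw}x$. Then
$U(\delta_w)=\Delta^w$ for imaginary $w$. For $0\le{\rm Re}\,w\le 1/2$ the arc
$\delta_w(I_{t/2})$ lies in the closed unit disc. The restriction of
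$\delta_{\pm 1/2}$ to $S^1$ is the reflection implemented by $J$. Put $K_1=I_t$
and $K_2=\delta_{1/2}(I_t)$. These intervals have disjoint closures. For
$a,b\in\A(I_t)$ put
$$a'=Ja^{\ast}J\in\A(K_2),\qquad b'=\Theta b^{\ast}\Theta\in\A(K_1),$$
$$F(z,w)=\la\Om,\,b'\,z^{L_0}\Delta^wa\,\Om\ra .$$
The function $F$ is holomorphic for $|z|<1$, $0<{\rm Re}\,w<1/2$, and continuous
on the closure of this domain. One has $F(z,0)=\Phi_z(a\otimes b)$.

We say that a frame has {\it type} $(z,w)$ if it is the identity on
$\overline{K_1}$ and equals $z\delta_{w-1/2}$ on $\overline{K_2}$. The curve in
the statement has a parametrization of type $(z,0)$, because $\delta_{-1/2}$
reverses the orientation of $S^1$. We claim that for every frame of type $(z,0)$
\begin{equation}\label{curve}
\Phi_z(a\otimes b)=\la b'a'\ra_{\G}.
\end{equation}

{\it Step 1. Real positions.} Let $|z|=1$ and $w=1/2+i\tau$, with $(z,w)$ close
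to $(1,1/2)$. Then $g=z\delta_{i\tau}$ preserves the circle. Since
$\Delta^{1/2}a\,\Om=a'\Om$, we have $F(z,w)=\la\Om,b'U(g)a'U(g)^{\ast}\Om\ra$.
Take for $\G$ a diffeomorphism of $S^1$ of type $(z,w)$ which is close to the
identity. Then $F(z,w)=\la b'a'\ra_{\G}$.

{\it Step 2. Continuation.} Let ${\cal V}\subset\C^{\ast}\times\C$ be the open
set of $(z,w)$ for which the arcs $\overline{K_1}$ and
$z\delta_{w-1/2}(\overline{K_2})$ are disjoint. It contains $(1,1/2)$, and all
points with $0<|z|<1$, $0\le{\rm Re}\,w\le 1/2$. A path in ${\cal V}$ lifts to a
path of frames of the corresponding types, by isotopy extension. Near any frame
the lift can be made holomorphic in $(z,w)$: multiply the displacement of the
second arc by a cut-off function on $S^1$. By Lemma 3, $\la b'a'\ra_{\G}$ is
therefore a germ of a holomorphic function of $(z,w)$, and isotopy of frames
gives its analytic continuation.

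Consider the germ at $(1,1/2)$ defined by the identity frame. By Step 1 it agrees
with $F$ on an open piece of $\{|z|=1,\ {\rm Re}\,w=1/2\}$. Boundary uniqueness,
applied in one variable at a time, shows that it agrees with $F$ at nearby
interior points. Hence its continuation along any path in
$\{0<|z|<1,\ 0<{\rm Re}\,w<1/2\}$ equals $F$. Passing to $w=0$, we get
(\ref{curve}) for some frame of type $(z,0)$. We also get it for the frames
obtained from this one by letting $z$ go any number of times around the origin.

{\it Step 3. Isotopy classes.} After an isotopy, two frames of the same type
agree near $\overline{K_1}\cup\overline{K_2}$. The complement of small disc
neighborhoods of the two image arcs is an annulus. The rest of each frame is a
pair of disjoint paths across this annulus, with fixed ends. Two such pairs
differ, up to isotopy, by a power of the Dehn twist. One turn of $z$ around the
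origin performs this twist. By Lemma 3 b), formula (\ref{curve}) holds for all
frames of type $(z,0)$.

{\it Step 4. The norm.} Both $a\mapsto a'$ and $b\mapsto b'$ are
$\ast$-anti-isomorphisms. By (N4), the map $a\otimes b\mapsto b'a'$ extends to a
normal $\ast$-anti-isomorphism of $\A(I_t)\overline{\otimes}\A(I_t)$ onto
$\A(K_1)\vee\A(K_2)$. It is an isometry. The Proposition now follows from
(\ref{curve}) and the definition of $\la\cdot\ra_{\G}$. $\blacksquare$

\section{Proof of the theorem from 2.2}

\subsection{A curve with a thin channel}

\begin{prp} Let $0<\beta\le 1/2$ and $0<t\le\beta/10$. Then
$\alpha\mapsto\Phi_{e^{i\alpha-\beta}}$, $0\le\alpha\le 2\pi$, is a norm
continuous family of normal functionals on $\A(I_t)\overline{\otimes}\A(I_t)$, and
\begin{equation}\label{sharp}
\log\|\Phi_{e^{-\beta}}\|\le\frac{\pi^2c}{24\beta}+Cc\log\frac1t ,
\end{equation}
\begin{equation}\label{crude}
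\log\|\Phi_{e^{i\alpha-\beta}}\|\le Cc\Bigl(\beta^{-10}+\log\frac1t\Bigr).
\end{equation}
\end{prp}

{\it Proof.} By Proposition 2 and Lemma 2 we have to find suitable curves and
winding functions. We work on the cylinder, with coordinates $(\theta,s)$. Let
$\rho$ be $t$ plus the distance to the set $\{(0,0),(0,\beta)\}$.

Let $\alpha=0$. Consider the closed polygon with successive vertices
$$(0,0),\quad(2\pi-t/2,\,0),\quad(2\pi-\beta,\,\beta/2),\quad(2\pi-t/2,\,\beta),$$
$$(t/2,\,\beta),\quad(1,\,1+\beta),\quad(2\pi,\,1+\beta),\quad(2\pi,0).$$
It goes forward along $s=0$, back along $s=\beta$, and forward along
$s=1+\beta$. Then it returns to its starting point through the gaps in the two
arcs. It is embedded and goes once around the cylinder. Its angles are bounded
away from zero. We round each corner within distance $\rho/100$, with curvature
at most $C/\rho$. The resulting curve $\G$ satisfies the hypothesis of
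Proposition 2 for $z=e^{-\beta}$. Its tangent angle is bounded by $\pi$ in
absolute value. It equals $0$ on the first arc and $\pi$ on the second.

On the channel $\Sigma=[2\beta,2\pi-2\beta]\times[0,\beta]$ we put
$\varphi=\pi s/\beta$. This contributes at most $2\pi^3/\beta$ to
$\int|\nabla\varphi|^2$. For $s\le -1$ and for $s\ge 2$ we put $\varphi=0$. Let
$R$ be the closure of the remaining region. We give it the path metric $d$
defined by the Euclidean length element divided by $\rho$.

The function $\varphi$ is already prescribed on the closed set
$E=(\G\cap R)\cup\partial R$, where $|\varphi|\le\pi$. Near any point of $R$, and
after rescaling by $\rho$, the set $E$ consists of boundedly many segments and
rounded corners. They either meet at angles bounded away from zero, or are at
distances bounded away from zero in $R$. (A path in $R$ between the two long
sides of $\Sigma$ crosses the strip $0<s<\beta$ at a place where
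$\rho\le 4\beta$.) Consequently, two points of $E$ whose distance $d$ is less
than a small absolute constant are joined in $E$ by a path of length at most
$Cd$. Along $E$ the derivative of $\varphi$ is at most $C/\rho$. So $\varphi$ is
$C$-Lipschitz on $E$ for the metric $d$. Extend it to $R$ with the same Lipschitz
constant. Then $|\nabla\varphi|\le C/\rho$ on $R$, and
$$\int|\nabla\varphi|^2\le\frac{2\pi^3}{\beta}+C\int_R\rho^{-2}
\le\frac{2\pi^3}{\beta}+C\log\frac1t .$$
This proves (\ref{sharp}).

For general $\alpha$ we apply the shear
$(\theta,s)\mapsto(\theta+\alpha\chi(s/\beta),s)$. Here $\chi$ is a fixed smooth
function, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. The image
of $\G$ satisfies the hypothesis of Proposition 2 for $z=e^{i\alpha-\beta}$. As a
winding function we take the angle of the image of the vector field
$(\cos\varphi,\sin\varphi)$. Outside the strip $\beta/3\le s\le 2\beta/3$ the
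shear is an isometry. Inside the strip $|\nabla\varphi|\le C/\beta$, the first
derivatives of the shear and of its inverse are at most $C/\beta$, and the second
derivatives are at most $C/\beta^2$. So the gradient of the new function is at
most $C\beta^{-5}$ there. This proves (\ref{crude}). $\blacksquare$

\subsection{A first estimate}

Let $n\ge 2$, $0<\beta\le 1/2$ and $t=\min(\beta/10,\,1/(4A_0n))$. By Cauchy's
formula and (\ref{crude}), the functional
$$\Phi^{(n)}(a\otimes b)=\la\Theta b\,\Om,P_na\,\Om\ra$$
extends to a normal functional on $\A(I_t)\overline{\otimes}\A(I_t)$, and
\begin{equation}\label{coeff}
\log\|\Phi^{(n)}\|\le\beta n+Cc(\beta^{-10}+\log n).
\end{equation}

\begin{lmm} The space $H_n$ is finite-dimensional, and
$\dim H_n\le 4\|\Phi^{(n)}\|^2$.
\end{lmm}

{\it Proof.} A normal functional on a tensor product is a norm limit of finite
sums of product functionals. Hence $a\mapsto\Phi^{(n)}(a\otimes\cdot)$ is a
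compact map from $\A(I_t)$ to its predual. By Corollary 2, applied to
$\Theta P_na\,\Om$, we have
$\|\Phi^{(n)}(a\otimes\cdot)\|\ge\|P_na\,\Om\|/2$. So the convex balanced set
$\{P_na\,\Om\,|\,a\in\A(I_t),\,\|a\|\le 1\}$ is precompact. By Corollary 2 and
the Hahn-Banach theorem, its closure contains the ball of radius $1/2$ in $H_n$.
Therefore $\dim H_n<\infty$.

Choose an orthonormal basis $(e_k)$ of $H_n$ and put
$\Psi_n=\sum_k e_k\otimes\Theta e_k$. Then $\|\Psi_n\|^2=\dim H_n$, and
$$\Phi^{(n)}(X)=\la\Psi_n,X(\Om\otimes\Om)\ra$$
for all $X\in\A(I_t)\overline{\otimes}\A(I_t)$. The vector $\Psi_n$ has energy
$2n$ in the conformal net $\A\otimes\A$. Corollary 2 for this net gives
$\|\Phi^{(n)}\|\ge\|\Psi_n\|/2$. $\blacksquare$

The operator $L_{-1}$ is injective on $H_1$, so $\dim H_1\le\dim H_2$, and
$\Psi_n$ is defined for all $n\ge 0$. Combining Lemma 4 with (\ref{coeff}), and
replacing $\beta$ by $\beta/2$, we obtain
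\begin{equation}\label{first}
\log\dim H_n\le\beta n+Cc(\beta^{-10}+\log n),\qquad n\ge 2,\quad 0<\beta\le 1/2 .
\end{equation}
In particular, $e^{-\beta L_0}$ is of trace class for every $\beta>0$.

\subsection{The sharp constant}

Fix $0<\beta\le 1/2$ and consider the vector
$$\Psi=\sum_{n\ge 0}e^{-\beta n}\Psi_n\in H\otimes H,\qquad
\|\Psi\|^2=\Tr e^{-2\beta L_0}\ge 1 .$$
Let $\Psi'$ be the partial sum over $n\le N$. By (\ref{first}) we have
$\|\Psi-\Psi'\|\le 1/10$ for some $N\le(Cc/\beta)^{11}$. Put
$t=\min(\beta/10,\,1/(4A_0N))$. Then $\log(1/t)\le C\log(3c/\beta)$.

On $\A(I_t)\overline{\otimes}\A(I_t)$ we have
$\Phi_{e^{-\beta}}(X)=\la\Psi,X(\Om\otimes\Om)\ra$. Corollary 2, applied to the
vector $\Psi'$ in the net $\A\otimes\A$, gives
$$\|\Phi_{e^{-\beta}}\|\ge\frac12\|\Psi'\|-\frac1{10}\ge\frac14\|\Psi\| .$$
Together with (\ref{sharp}) this yields
$$\log\Tr e^{-2\beta L_0}\le\frac{\pi^2c}{12\beta}+Cc\log\frac{3c}{\beta}.$$
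It remains to replace $2\beta$ by $\beta$. Theorem 1 is proved. $\blacksquare$

\section{The moduli space of chiral theories}

\subsection{Compactness}

Let $\A_i$ be a sequence of conformal nets on spaces $H^{i}$, and let $H$ be a
graded Hilbert space with finite-dimensional components $H_n$. An
{\it identification} is a sequence of partial isometries $W_i:H\to H^i$ which
preserve the grading, such that for each $n$ and all large $i$ the map
$W_i:H_n\to H^i_n$ is unitary. A bounded sequence of operators $x_i$ on $H^i$
{\it converges} to $x$ if $x_iW_i\psi-W_ix\psi\to 0$ for all $\psi\in H$, and the
same holds for the adjoints.

\begin{dfn} We say that $\A_i$ converges to a conformal net $\A$ on $H$ if there
is an identification preserving the vacua, such that:

a) The central charges and the matrix elements of all $L_m$ converge.

b) The limits of convergent sequences $x_i\in\A_i(I)$ generate $\A(I)$.

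c) For every bounded sequence $x_i\in\A_i(I)$, all weak limit points of
$W_i^{\ast}x_iW_i$ belong to $\A(I)$.
\end{dfn}

\begin{thm} Every sequence of conformal nets with bounded central charges has a
subsequence which converges to a conformal net.
\end{thm}

{\it Proof.} We pass to subsequences without changing the notation. By
Corollary 1 we may assume that each $\dim H^i_n$ is eventually constant. This
gives a space $H$ and an identification preserving the vacua.

By the bound in (N3) we may assume that a) holds. The limits form a unitary
representation of the Virasoro algebra, which integrates to a representation $U$
on $H$. For a real vector field $v$ and a vector $\psi$ of finite energy, the same
bound gives $T_i(v)W_i\psi-W_iT(v)\psi\to 0$. These vectors form a core, so
$e^{iT_i(v)}$ converges to $e^{iT(v)}$. The simple group ${\rm Diff}_+(S^1)$ is
generated by flows. Hence $U_i(\gamma)$ converges to $U(\gamma)$ for every
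$\gamma$, after a choice of phases.

For each $n$ choose a countable dense set of unit vectors $\psi\in H_n$. By
Corollary 2 there are an interval $I$, depending only on $n$, and contractions
$x_i\in\A_i(I)$ with $\la W_i\psi,x_i\Om\ra\ge 1/2$ for large $i$. We may assume
that $W_i^{\ast}x_iW_i$ has a weak limit $x_\psi$ for each of these $\psi$.

Now define $\A(I)$ by b). Products and adjoints of convergent sequences converge,
so the axioms a), b), c) of Definition 1 pass to the limit. It remains to check
that $\Om$ is cyclic. Average the operators $x_i$ above over rotations, with a
smooth weight of small support. This enlarges $I$ slightly, and multiplies the
block of $x_i$ between $H^i_n$ and $H^i_m$ by a rapidly decreasing function of
$m-n$. Each block converges in norm. So the averages converge, in our sense, to
the corresponding average of $x_\psi$. Letting the support shrink, we see that
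$x_\psi\Om$ lies in the cyclic subspace of $\Om$. This subspace is invariant under
rotations. Since $\la\psi,x_\psi\Om\ra\ge 1/2$ and $\|x_\psi\|\le 1$, no unit
vector of $H_n$ is orthogonal to it. Hence $\A$ is a conformal net.

Finally, a weak limit point as in c) commutes with $\A(I')$. By (N1) it belongs
to $\A(I)$. $\blacksquare$

\subsection{Rational theories}

Let $V$ be a strongly rational unitary vertex operator algebra. We assume that
its irreducible modules $M_0=V,M_1,\dots,M_r$ are unitary, and that $V$ is
strongly local in the sense of [CKLW]. Then $V$ is the space of finite energy
vectors of a conformal net with the same central charge ([CKLW]). Let
$\chi_k(\tau)={\rm Tr}_{M_k}e^{2\pi i\tau(L_0-c/24)}$ be the characters, $d_k$
the quantum dimensions, and $\mu=\sum d_k^2$ the global dimension.

H\"ohn has conjectured that there are only finitely many algebras with a given
central charge and a given category of modules ([Ho]). We obtain this on the
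level of characters.

\begin{cor} For given $c_0$ and $\mu_0$, only finitely many collections
$(\chi_0,\dots,\chi_r)$ occur for such algebras with $c\le c_0$ and
$\mu\le\mu_0$.
\end{cor}

{\it Proof.} The modules form a modular category ([Hu]). The characters transform
under $SL(2,\Z)$ by unitary matrices $S,T$, which are determined by the category
and by $c$ ([Zh], [Hu]). One has $S_{0k}>0$, $d_k=S_{0k}/S_{00}\ge 1$, and $d_k$
is the spectral radius of the fusion matrix of $M_k$ ([DJX]). Thus $r<\mu_0$.
There are finitely many modular categories of given rank ([BNRW]), and the
relation $(ST)^3=S^2$ determines $c$ modulo $8$. So we may fix $c$, $S$ and $T$.

The numbers $S_{kl}/S_{0l}$ are eigenvalues of the fusion matrix of $M_k$. Hence
$$\chi_k(i)=\sum_lS_{kl}\chi_l(i)\le d_k\sum_lS_{0l}\chi_l(i)=d_k\chi_0(i).$$
By Theorem 1 the right-hand side is bounded in terms of $c_0$ and $\mu_0$. The
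eigenvalues of $L_0$ on $M_k$ are non-negative, and $T$ fixes them modulo $\Z$.
So there are finitely many possibilities for the terms of $\chi_k$ with
$L_0\le c/24$.

If two collections have the same such terms, then
$\sum_k|\chi_k-\widetilde\chi_k|^2$ is a subharmonic modular invariant function
which tends to zero at the cusp. By the maximum principle it vanishes.
$\blacksquare$

\subsection{Non-chiral theories}

For the product of a chiral and an antichiral theory the gap is at least $1$, and
Theorem 2 gives the compactness conjectured in [KS]. More generally, Corollary 1
bounds the number of holomorphic fields of each spin in any CFT whose holomorphic
fields generate a conformal net.

Proposition 1 has no analog for general non-chiral theories. For a sigma model
on a very large torus, a state of small energy can be concentrated in a small
part of the target. Such a state differs from the vacuum on very short
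intervals. In our proof the difference is in Step 1 of Section 3.2, where the
integrality of $L_0$ makes $G$ single-valued.

\begin{rmk} We do not know whether a lower bound on the gap can replace
integrality. Physical arguments suggest that near singular K3 sigma models a
continuous spectrum appears above a positive gap (see [LSSWY]). If so, the
non-chiral conjecture needs an additional hypothesis.
\end{rmk}

\section{Appendix: vacuum expectation value of a diffeomorphism}

Here we prove Lemma 2. After a M\"obius transformation, any frame has $0$ on its
left and $\infty$ on its right. We normalize $f_+(0)=0$, $f_-(\infty)=\infty$,
and put $\lambda=\log|f_+'(0)/f_-'(\infty)|$. The universal Liouville action of
the curve (which is $\pi$ times its Loewner energy) is
$${\bf S}=\int_{|\zeta|<1}\Bigl|\frac{f_+''}{f_+'}\Bigr|^2+
\int_{|\zeta|>1}\Bigl|\frac{f_-''}{f_-'}\Bigr|^2+4\pi\lambda .$$

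\subsection{Reduction to the free boson}

The number $m_c=|\la\xi_-,\xi_+\ra|=|\la\Om,U(\gamma)\Om\ra|$, where
$\gamma=f_-^{-1}\circ f_+$, depends only on $\gamma$ and on the unitary vacuum
module of the Virasoro algebra with central charge $c$. Such modules exist for
all $c\ge 1$. Taking tensor products, we see that $m_{c+c'}=m_cm_{c'}$. Also
$m_c\le 1$. Hence $m_c^k=m_{kc}$ lies between $m_1^{kc+2}$ and $m_1^{kc-2}$ for
all large integers $k$, and so $m_c=m_1^c$.

For $c=1$ we compute in the bosonic Fock space. There $U(\gamma)\Om$ is a Gaussian
vector, and $m_1=\det(1-ZZ^{\ast})^{1/4}$, where $Z$ is the point of the infinite
Siegel disc attached to $\gamma$ ([Se]). Takhtajan and Teo identify $Z$ with a
Grunsky operator of the curve, and prove that
$\log\det(1-ZZ^{\ast})=-{\bf S}/12\pi$ ([TT], Chapter 2). Therefore
$$|\la\xi_-,\xi_+\ra|=\exp(-c\,{\bf S}/48\pi)\ne 0 .$$

\subsection{The action and the winding function}

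We bound ${\bf S}$ by means of an identity due to Viklund and Wang [VW]. We
include its short derivation. Consider the harmonic functions
$$\varphi_{\pm}=\arg(\zeta f_{\pm}'/f_{\pm}),\qquad
\eta_{\pm}=\arg(f_{\pm}/\zeta),\qquad
u_{\pm}=\log|f_{\pm}/\zeta| ,$$
and transport them by $f_{\pm}$ to the two sides of the curve. On the curve,
$\varphi_{\pm}$ is the tangent angle in the cylinder up to a constant, and
$u_{\pm}=-s$. Since $\arg f_{\pm}'=\varphi_{\pm}+\eta_{\pm}$, we have
$${\bf S}=\sum_{\pm}\int|\nabla\varphi_{\pm}+\nabla\eta_{\pm}|^2+4\pi\lambda .$$

The function $\eta_{\pm}$ is conjugate to $u_{\pm}$. By Green's formula, the two
cross terms $\int\nabla\varphi_{\pm}\cdot\nabla\eta_{\pm}$ are the integrals of
the tangent angle against $ds$ over the curve, taken with opposite signs. So they
cancel. Next, $u_{\pm}$ differs from $-s$ by a Green's function of the
corresponding side, up to sign. Green's formula then gives
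$$\sum_{\pm}\int|\nabla\eta_{\pm}|^2=\sum_{\pm}\int|\nabla u_{\pm}|^2
=2\pi\bigl(u_-(\infty)-u_+(0)\bigr)=-2\pi\lambda .$$
In particular $\lambda\le 0$, and
$${\bf S}=\sum_{\pm}\int|\nabla\varphi_{\pm}|^2+2\pi\lambda
\le\sum_{\pm}\int|\nabla\varphi_{\pm}|^2 .$$
By the Dirichlet principle the last sum is at most $\int|\nabla\varphi|^2$ for any
winding function $\varphi$. Lemma 2 is proved. $\blacksquare$

\vspace{10mm}

{\bf References}

\vspace{3mm}

{\setlength{\parskip}{2mm}

[BDL] D. Buchholz, C. D'Antoni, R. Longo, Nuclearity and thermal states in
conformal field theory, Comm. Math. Phys. 270 (2007), 267-293.

[BGL] R. Brunetti, D. Guido, R. Longo, Modular structure and duality in conformal
quantum field theory, Comm. Math. Phys. 156 (1993), 201-219.

[BL] H. Blum, Y. Liu, Valuative independence for Calabi-Yau varieties,
arXiv:2604.27890.

[BNRW] P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, Rank-finiteness for modular
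categories, J. Amer. Math. Soc. 29 (2016), 857-881.

[Ca] J. Cardy, Operator content of two-dimensional conformally invariant
theories, Nuclear Phys. B 270 (1986), 186-204.

[CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, From vertex operator
algebras to conformal nets and back, Mem. Amer. Math. Soc. 254 (2018), no. 1213.

[DJX] C. Dong, X. Jiao, F. Xu, Quantum dimensions and quantum Galois theory,
Trans. Amer. Math. Soc. 365 (2013), 6441-6469.

[FJ] K. Fredenhagen, M. J\"or{\ss}, Conformal Haag-Kastler nets, pointlike
localized fields and the existence of operator product expansions, Comm. Math.
Phys. 176 (1996), 541-554.

[FQS] D. Friedan, Z. Qiu, S. Shenker, Details of the non-unitarity proof for
highest weight representations of the Virasoro algebra, Comm. Math. Phys. 107
(1986), 535-542.

[GF] F. Gabbiani, J. Fr\"ohlich, Operator algebras and conformal field theory,
Comm. Math. Phys. 155 (1993), 569-640.

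[GW] R. Goodman, N. Wallach, Projective unitary positive-energy representations
of ${\rm Diff}(S^1)$, J. Funct. Anal. 63 (1985), 299-321.

[Ha] U. Haagerup, The standard form of von Neumann algebras, Math. Scand. 37
(1975), 271-283.

[HKS] T. Hartman, C. Keller, B. Stoica, Universal spectrum of 2d conformal field
theory in the large $c$ limit, JHEP 09 (2014), 118.

[Ho] G. H\"ohn, Genera of vertex operator algebras and three-dimensional
topological quantum field theories, Fields Inst. Commun. 39 (2003), 89-107.

[HS] S. Hellerman, C. Schmidt-Colinet, Bounds for state degeneracies in 2D
conformal field theory, JHEP 08 (2011), 127.

[HT] A. Henriques, J. Tener, Every conformal net has an associated unitary VOA,
preprint, 2025.

[Hu] Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, Commun.
Contemp. Math. 10 (2008), 871-911.

[KL] Y. Kawahigashi, R. Longo, Noncommutative spectral invariants and black hole
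entropy, Comm. Math. Phys. 257 (2005), 193-225.

[KS] M. Kontsevich, Y. Soibelman, Homological mirror symmetry and torus
fibrations, math.SG/0011041.

[Li] Y. Li, Valuative independence and metric SYZ conjecture, arXiv:2605.00516.

[LSSWY] Y.-H. Lin, S.-H. Shao, D. Simmons-Duffin, Y. Wang, X. Yin, $N=4$
superconformal bootstrap of the K3 CFT, JHEP 05 (2017), 126.

[MTW] V. Morinelli, Y. Tanimoto, M. Weiner, Conformal covariance and the split
property, Comm. Math. Phys. 357 (2018), 379-406.

[Se] G. Segal, Unitary representations of some infinite dimensional groups, Comm.
Math. Phys. 80 (1981), 301-342.

[SW] R. Streater, A. Wightman, PCT, spin and statistics, and all that, Benjamin,
1964.

[To] V. Toledano Laredo, Integrating unitary representations of
infinite-dimensional Lie groups, J. Funct. Anal. 161 (1999), 478-508.

[TT] L. Takhtajan, L.-P. Teo, Weil-Petersson metric on the universal
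Teichm\"uller space, Mem. Amer. Math. Soc. 183 (2006), no. 861.

[VW] F. Viklund, Y. Wang, The Loewner-Kufarev energy and foliations by
Weil-Petersson quasicircles, Proc. London Math. Soc. 128 (2024).

[Zh] Y. Zhu, Modular invariance of characters of vertex operator algebras, J.
Amer. Math. Soc. 9 (1996), 237-302.

}

\end{document}
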